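\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\title{\vspace{-1cm}Power-law vorticity at a wall:\\ existence and uniqueness for the planar Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-14mm}

\begin{abstract}
We consider the Euler equations in a smooth, bounded, simply connected planar domain, with initial vorticity that diverges along the entire boundary like the distance to the power $-\alpha$, for any $0<\alpha<1$. We prove that this singular layer is propagated for a positive time. No symmetry, smallness or analyticity is assumed, and away from the boundary the vorticity need only be bounded. Although the velocity is far from Osgood continuous, the solution is unique among all Lagrangian solutions with bounded velocity. For $\alpha<1/2$, it is the only weak solution with square integrable vorticity.
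\end{abstract}

An ideal fluid occupying a bounded, simply connected domain $\Omega\subset\mathbb{R}^2$ with smooth boundary is governed by
\begin{align}
\partial_t\omega+u\cdot\nabla\omega&=0,\qquad \omega|_{t=0}=\omega_0,\label{euler}\\
u=(\partial_2\psi,-\partial_1\psi),\qquad-\Delta\psi&=\omega,\qquad\psi|_{\partial\Omega}=0.\label{bs}
\end{align}
What is known about this Cauchy problem depends on how large $\omega_0$ is allowed to be.
\begin{itemize}
\item If $\omega_0$ is bounded, or if its $L^p$ norms grow slowly enough (like $\log p$, say), there is a unique global solution, by theorems of Yudovich \cite{Y63,Y95}; see also \cite{CS}. The velocity then has an Osgood modulus of continuity.
\item If $\omega_0\in L^p$ for some $p>1$, weak solutions exist \cite{DM,Lions}.
\item In the presence of a force, such solutions need not be unique, as Vishik showed \cite{V18}. Non-uniqueness for unbounded vorticity is also the subject of the recent preprints \cite{Choi,HQSZ}.
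\end{itemize}
Beyond Yudovich's class, one must therefore expect the shape of a singularity to matter as much as its size. The problem is to identify the unbounded vorticities that still determine the motion. The classes of \cite{V99,BK,BH} keep the velocity within logarithmic factors of Lipschitz. Elgindi, Murray and Said \cite{EMS} found a local well-posedness class beyond that of Yudovich, in which the singularity sits at a point.

Here we solve this problem, locally in time, for vorticity that diverges monotonically at the wall. A special case of Theorems \ref{exist} and \ref{unique} reads as follows. Let $0<\alpha<1$. Suppose that $\omega_0$ is bounded on compact subsets of $\Omega$ and that, near the boundary,
\begin{equation}\label{example}
\omega_0=\frac{a}{\dist(\cdot,\partial\Omega)^{\alpha}}+g,
\end{equation}
where $a$ and $g$ are smooth up to $\partial\Omega$ and $a>0$. Then there are $T>0$ and a solution on $[-T,T]$ which, near the boundary, satisfies
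\begin{equation}\label{persist}
C^{-1}\dist(\cdot,\partial\Omega)^{-\alpha}\le\omega(t)\le C\dist(\cdot,\partial\Omega)^{-\alpha}.
\end{equation}
No other Lagrangian solution with bounded velocity starts from $\omega_0$. If $\alpha<1/2$, no other weak solution with vorticity in $L^\infty_tL^2_x$ does.

The vorticity \eqref{example} lies in $L^p$ only for $p<1/\alpha$, so the result reaches down to every exponent $p>1$. Computing the circulation around small boxes shows that the velocity is no better than $C^{1-\alpha}$ at any boundary point. The value $\alpha=6/7$ gives the one-seventh power profile familiar from wall turbulence. Apart from steady flows that extremize a conserved quantity, we know of no earlier uniqueness theorem for vorticity diverging like a power along a curve.

The proofs treat the layer as a superposition of nested vortex patches, weighted by a positive measure of infinite mass. Each patch boundary moves in the field of all the others, and this interaction loses derivatives. Its leading part, however, is antisymmetric in the $L^2$ space of that measure. Existence follows by coupling an energy estimate in this space with a pointwise estimate for the spacing of the curves. Uniqueness follows from a nonlinear form of the same energy, which makes sense for an arbitrary Lagrangian solution.

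Several of these ingredients have a history. Regularity along a family of material curves is the basis of the theory of vortex patches \cite{Chemin,BC}, and Jeon and Zlato\v{s} \cite{JZ} recently used a decomposition into level sets to construct rough solutions of the generalized SQG equation. A monotone vorticity is known to produce a cancellation in the hydrostatic Euler equations. In that setting Brenier used material curves as coordinates, as well as a relative entropy \cite{B99,B03}, and Masmoudi and Wong obtained Sobolev estimates \cite{MW}. Weighting the symmetric difference of two sets by a distance is standard in the stability theory of patches \cite{SV}.

We construct the solution in \S\ref{secexist} and prove that it is unique in \S\ref{secunique}. We do not know whether the layer survives for all time; see Remark \ref{global}.

\section{Propagation of a singular layer}\label{secexist}

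Near $\partial\Omega$ we use coordinates $(x,y)\in\T\times[0,y_0]$, where $\T=\mathbb{R}/|\partial\Omega|\mathbb{Z}$. Here $x$ is the counterclockwise arclength of the nearest boundary point. If $\sigma$ is the distance to $\partial\Omega$ and $\kappa$ is the curvature, we put $y=\sigma-\kappa(x)\sigma^2/2$. These coordinates are smooth and positively oriented, and the area element is ${\rm d}x\dd y$. Particles therefore move by
\begin{equation}\label{ode}
\dot x=\partial_y\psi,\qquad\dot y=-\partial_x\psi .
\end{equation}

We say that $\omega_0$ has a \emph{monotone layer of order} $\alpha\in(0,1)$ if there are a smooth function $h_0:\T\times(0,7]\to(0,y_0)$ and a smooth nonincreasing function $W$ on $(0,7]$ such that
\begin{gather}
h_0(x,0+)=0,\qquad\inf\partial_\lambda h_0>0,\qquad\sup|\partial_x^k\partial_\lambda h_0|<\infty\quad\text{for all }k\ge0,\label{h0}\\
\omega_0(x,h_0(x,\lambda))=W(\lambda)\le C\lambda^{-\alpha},\label{W}
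\end{gather}
and $\omega_0$ is bounded outside $\{y\le h_0(x,7)\}$. We call $\lambda$ the \emph{label} of the point $(x,h_0(x,\lambda))$. The number $7$ is a normalization, since labels can be rescaled.

The data \eqref{example} are of this kind, with $W$ a multiple of $\lambda^{-\alpha}$. Indeed, $\omega_0=y^{-\alpha}(\tilde a+y^\alpha g)$ with $\tilde a$ smooth and positive. Setting $\lambda=\omega_0^{-1/\alpha}$ gives $\log\lambda=\log y+f(x,\log y)$. For small $y$, the function $f$ is bounded together with all its derivatives, and its derivative in $\log y$ is small. The inverse relation has the same form, and this yields \eqref{h0}.

By a \emph{weak solution} on $[-T,T]$ we mean a field $u\in C([-T,T];L^2)$, given by \eqref{bs} with $\omega\in L^\infty_tL^p_x$ for some $p>1$, that solves the velocity form of the Euler equations in distributions and attains the initial datum. We use the following facts from the theory of DiPerna and Lions \cite{DL}. Let $u\in L^\infty_tW^{1,p}_x$ be divergence free and tangent to $\partial\Omega$.
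\begin{itemize}
\item The field $u$ has a unique measure preserving flow $\Phi_t$.
\item If $f_0\in L^{p'}$, with $p'$ the dual exponent, then $f_0\circ\Phi_t^{-1}$ is the only solution of the transport equation in $L^\infty_tL^{p'}_x$ with datum $f_0$.
\item If smooth fields of the same kind converge to $u$ in $L^1$, and data converge to $f_0$ in $L^1$, then the transported functions converge to $f_0\circ\Phi_t^{-1}$ in $L^1$.
\end{itemize}
(The case of $\Omega$ reduces to that of the plane by extending the stream function. Since $u$ is tangent, Hardy's inequality shows that a solution extended by zero is still a solution.) A weak solution is \emph{Lagrangian} if $\omega(t)=\omega_0\circ\Phi_t^{-1}$. When $p\ge2$, every weak solution satisfies \eqref{euler} in distributions and is Lagrangian by the second fact.

\begin{theorem}[propagation of monotone layers]\label{exist}
Let $\omega_0$ have a monotone layer of order $\alpha$, and let $m\ge4$ be an integer such that
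\[
\beta:=1-\frac1{m-2}>\alpha .
\]
Then there are $T>0$ and a Lagrangian solution on $[-T,T]$ with bounded velocity and the following structure. There is a function $h(x,\lambda,t)$, defined for $0\le\lambda\le4$, such that
\begin{equation}\label{structure}
\omega(x,h(x,\lambda,t),t)=W(\lambda)\qquad\text{for }0<\lambda\le 4,
\end{equation}
and
\[
h(x,0,t)=0,\qquad\partial_\lambda h\ge C^{-1},\qquad|\partial_x^k\partial_\lambda h|\le C\quad\text{for }0\le k\le m .
\]
Outside $\{y\le h(x,4,t)\}$ the vorticity is bounded.
\end{theorem}

In particular, $h$ is comparable to $\lambda$, which gives \eqref{persist}. Layers of the opposite sign are covered by the symmetry $\omega(t)\mapsto-\omega(-t)$.

\begin{proof}
\emph{Step 1: decomposition and approximation.} Let $d_0$ be the label where the label is at most $5$, and let $d_0=5$ on the rest of $\Omega$. Fix a smooth cutoff $0\le\chi\le1$ that equals $1$ on $(0,2]$ and vanishes on $[3,\infty)$. Set
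\[
{\rm d}\mu=-\chi(\lambda)W'(\lambda)\dd\lambda,\qquad b_0=\omega_0-\int\one_{\{d_0<\lambda\}}\dd\mu(\lambda).
\]
The function $b_0$ is bounded, smooth in the layer, and constant on $\{d_0\le2\}$. The measure $\mu$ is nonnegative. Its mass may be infinite, but \eqref{W} gives
\begin{equation}\label{moment}
\int(\lambda+\lambda^\beta)\dd\mu(\lambda)<\infty .
\end{equation}

For $0<\varepsilon<1/4$, let $\mu_\varepsilon\le\mu$ be obtained by smoothly cutting off $\mu$, so that $\mu_\varepsilon=0$ on $(0,\varepsilon)$ and $\mu_\varepsilon=\mu$ on $(2\varepsilon,\infty)$. Choose uniformly bounded functions $b_0^\varepsilon\in C^\infty(\overline\Omega)$ that agree with $b_0$ at labels $\lambda\le6$ and converge to $b_0$ almost everywhere. Then
\[
\omega_0^\varepsilon=b_0^\varepsilon+\int\one_{\{d_0<\lambda\}}\dd\mu_\varepsilon(\lambda)
\]
belongs to $C^\infty(\overline\Omega)$ and converges to $\omega_0$ in $L^p$ for $p<1/\alpha$. It generates a global smooth solution.

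Until Step 4 we work with this solution and drop the index $\varepsilon$, including from $\mu_\varepsilon$. Let $\Phi_t$ be its flow, and put $d=d_0\circ\Phi_t^{-1}$ and $b=b_0\circ\Phi_t^{-1}$. Then
\begin{equation}\label{split}
\omega=\omega_{\sf s}+b,\qquad\omega_{\sf s}=\int\one_{\{d<\lambda\}}\dd\mu(\lambda).
\end{equation}
We split the stream function accordingly as $\psi=\psi_{\sf s}+\psi_b$.

\emph{Step 2: motion of the level curves.} For small times and $0<\lambda\le4$, the curve $\{d=\lambda\}$ is a graph $y=h(x,\lambda,t)$. Put
\[
\rho=\partial_\lambda h,\qquad\Psi(x,\lambda,t)=\psi(x,h,t),\qquad V(x,\lambda,t)=(\partial_y\psi)(x,h,t).
\]
The curves are material and $\partial_\lambda\Psi=\rho V$. Hence \eqref{ode} gives
\begin{equation}\label{contour}
\partial_th=-\partial_x\Psi,\qquad\partial_t\rho+\partial_x(\rho V)=0 .
\end{equation}
Let $s=2m$. We write $\langle\cdot,\cdot\rangle_\mu$ and $\|\cdot\|_\mu$ for the inner product and norm of $L^2({\rm d}x\dd\mu)$, and define
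\begin{gather*}
E=\|\partial_x^sh\|_\mu^2,\qquad F=\sup_{0<\lambda\le4}\|\partial_x^{s-1}h(\cdot,\lambda)\|_{L^2(\T)}^2,\\
N=\sup_{x,\ 0<\lambda\le4}\Big(\sum_{k=0}^m|\partial_x^k\rho|+\frac1\rho+\frac1{y_0-h}\Big).
\end{gather*}
By \eqref{h0}, $|\partial_x^kh_0|\le C_k\lambda$ for every $k$. So \eqref{moment} bounds $E+F+N$ at time zero by a constant $K$ independent of $\varepsilon$.

The curves are the images of the initial ones under a smooth flow. Thus, as long as they remain graphs of bounded slope inside the coordinate chart, $h$ retains the properties \eqref{h0}, with constants that may depend on $\varepsilon$, and $E+F+N$ is continuous in time. A bound on $N$ controls both the slopes and the distance to the edge of the chart. We may therefore argue by continuity, on a time interval around zero on which
\begin{equation}\label{boot}
E+F+N\le K+1,\qquad|t|\le1 .
\end{equation}
Constants in $\lesssim$ and $\approx$ may depend on $\Omega$, $m$, $K$ and the data, but not on $\varepsilon$.

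\emph{Step 3: the estimates.} Let $G$ be the Green function of $\Omega$, written in our coordinates, and set
\[
\cG f(x,\lambda)=\iint G\big(x,h(x,\lambda);x',h(x',\lambda')\big)f(x',\lambda')\dd x'\dd\mu(\lambda').
\]
Lemma \ref{tangential} below shows that, under \eqref{boot},
\begin{gather}
|\partial_x\Psi|+\sum_{k=0}^{m+1}|\partial_x^kV|\lesssim1,\label{low}\\
\|\cG f(\cdot,\lambda)\|_{L^2}\lesssim\sqrt\lambda\,\|f\|_\mu,\qquad|\langle f,\cG\partial_xf\rangle_\mu|\lesssim\|f\|_\mu^2,\label{skew}
\end{gather}
and that, for $2\le k\le s+1$,
\begin{equation}\label{expand}
\partial_x^k\Psi=V\partial_x^kh+\cG\partial_x^kh+R_k,\qquad\|R_k(\cdot,\lambda)\|_{L^2}\lesssim\sqrt\lambda+\|h(\cdot,\lambda)\|_{H^{k-1}} .
\end{equation}

Let $\eta=\partial_x^sh$. By \eqref{contour} and \eqref{expand} with $k=s+1$,
\[
\frac12\frac{{\rm d}E}{{\rm d}t}=\frac12\langle\eta,\eta\,\partial_xV\rangle_\mu-\langle\eta,\cG\partial_x\eta\rangle_\mu-\langle\eta,R_{s+1}\rangle_\mu .
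\]
The first two terms are bounded by \eqref{low} and \eqref{skew}. The third is bounded by \eqref{moment}, because $\|h(\cdot,\lambda)\|_{H^s}\lesssim\lambda+\|\eta(\cdot,\lambda)\|_{L^2}$. Hence $E(t)\le E(0)+C|t|$.

For each fixed $\lambda$, \eqref{expand} with $k=s$ gives
\[
(\partial_t+V\partial_x)\partial_x^{s-1}h=-\cG\eta-R_s .
\]
The right side is bounded in $L^2(\T)$, uniformly in $\lambda$. Since $\partial_xV$ is bounded, $F(t)\le F(0)+C|t|$.

Finally, \eqref{contour} and \eqref{low} show that $\partial_t+V\partial_x$, applied to $1/\rho$, to $1/(y_0-h)$, or to $\partial_x^k\rho$ with $k\le m$, gives a bounded function. Hence $N(t)\le N(0)+C|t|$. These three bounds improve \eqref{boot} for small $|t|$. It follows that \eqref{boot} holds on an interval $[-T,T]$ independent of $\varepsilon$.

\emph{Step 4: the limit.} On $\{d\le4\}$ we have $\partial_y\psi=V$ and $\partial_x\psi=\partial_x\Psi-V\partial_xh$, which are bounded by \eqref{low}. On $\{d\ge1\}$ the velocity is bounded by Lemma \ref{interior}. Fix $1<p<1/\alpha$. Then $u^\varepsilon$ is bounded in $L^\infty_t(L^\infty\cap W^{1,p})$. Also $\partial_tu^\varepsilon$ is bounded in $L^\infty_tL^p$, since $u^\varepsilon\omega^\varepsilon$ is.

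Along a subsequence, $u^\varepsilon$ therefore converges in $C([-T,T];L^2)$ to a weak solution with bounded velocity. It is Lagrangian by the stability statement recalled above. The functions $h^\varepsilon$ are uniformly Lipschitz in $(x,\lambda,t)$, so we may assume that they converge uniformly. Their bounds pass to the limit, and \eqref{structure} follows.
\end{proof}

\subsection{Estimates for the stream function}

We now prove the estimates used above. In Lemmas \ref{interior} and \ref{tangential}, the solution is the smooth approximation and \eqref{boot} is in force. We first deal with the fluid away from the wall. The persistence of smoothness away from a singular set is a familiar principle; see \cite[\S2.2]{DEL} for the case of an isolated singularity.

\begin{lemma}\label{interior}
On $\{d\ge1\}$ we have $|u|\lesssim1$, and $\|\nabla u\|_{L^q(\{d\ge1\})}\lesssim q$ for all $2\le q<\infty$. The functions $d$ and $(5-d)b$ have Lipschitz norms $\lesssim1$ on $\Omega$. For each $k$, we have $|\nabla^k\psi_b|\lesssim1$ on $\{d\le4\}$.
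\end{lemma}

\begin{proof}
The vorticity is bounded on $\{d>1/2\}$ and bounded in $L^1(\Omega)$. On $\{d>1/2\}$, the stream function is thus the Newtonian potential of a bounded function plus a harmonic function that is bounded in $L^1$. By the bound on $N$, the set $\{d\ge1\}$ lies at distance $\gtrsim1$ from $\{d\le1/2\}$. The first two claims follow from the Calder\'on--Zygmund inequality and interior estimates for harmonic functions. The same decomposition shows that $u$ is log-Lipschitz on $\{d\ge1\}$.

The set $\{d\ge1\}$ moves with the fluid. By Osgood's lemma, $\Phi_t$ restricted to $\{d_0\ge1\}$ and its inverse are H\"older continuous, with an exponent $\gamma\in(0,1)$ and constants independent of $\varepsilon$. Consider the annuli formed by particles whose labels lie in a subinterval of $(1,6)$. If one such interval is compactly contained in another, the smaller annulus stays at distance $\gtrsim1$ from the boundary of the larger.

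At these labels the initial vorticity is smooth and independent of $\varepsilon$, so $\omega$ is bounded in $C^{\gamma}$ there. Suppose that $\omega$ is bounded in $C^{k,\gamma}$ on one such annulus. Schauder estimates bound $u$ in $C^{k+1,\gamma}$ on any smaller one. The equation for the flow then bounds $\Phi_t$ in $C^{k+1,\gamma}$ on any annulus smaller still. Since $\det\nabla\Phi_t=1$, the same holds for $\Phi_t^{-1}$, and hence for $\omega$.

By induction, all derivatives of $\Phi_t^{-1}$ are bounded at labels $3/2\le\lambda\le11/2$. As $b$ is constant on $\{d\le2\}$, all derivatives of $b$ are bounded at labels $\lambda\le11/2$. Together with the bound on $N$, this gives the Lipschitz bounds. The last claim follows from local elliptic regularity up to the boundary, since $b$ is bounded on all of $\Omega$.
\end{proof}

Near the wall we need information on the Green function. For points $X=(x,y)$ and $X'=(x',y')$, let
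\[
r=|x-x'|+|y-y'|,\qquad r_+=r+y+y',
\]
where $|x-x'|$ is the distance in $\T$. Call a vector $(v,v')\in\mathbb{R}^2\times\mathbb{R}^2$ \emph{admissible} at $(X,X')$ if
\[
|v|+|v'|\lesssim1,\qquad|v_2|\lesssim y,\qquad|v_2'|\lesssim y',\qquad|v-v'|\lesssim r .
\]
We write $\cD f$ for any differential $D^jf(X,X')$ of order $0\le j\le s+1$, evaluated on $j$ admissible vectors.

\begin{lemma}\label{green}
For $X\ne X'$ we have
\[
|\cD G|\lesssim G\lesssim\log\Big(1+\frac{yy'}{r^2}\Big),\qquad|\cD\partial_yG|\lesssim\frac{y'}{r\,r_+},\qquad|(\partial_y+\partial_{y'})\partial_yG|\lesssim\frac1{r\,r_+}.
\]
\end{lemma}

\begin{proof}
Let $z$ be a conformal map of $\Omega$ onto the unit disc. It extends to a smooth diffeomorphism of the closures. Put $\zeta=1-|z|^2$, which is $y$ times a smooth positive function, and let primes denote evaluation at $X'$. With $A=|z-z'|^2\approx r^2$ and $B=A+\zeta\zeta'\approx r_+^2$, we have
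\[
4\pi G=\log\Big(1+\frac{\zeta\zeta'}A\Big),\qquad4\pi\,\partial_yG=\frac{\zeta'\,\partial_y\zeta}B-\frac{\zeta\zeta'}B\,\frac{\partial_yA}A .
\]
Admissibility gives $|\cD(z-z')|\lesssim r$, $|\cD\zeta|\lesssim y$ and $|\cD\zeta'|\lesssim y'$. Therefore
\[
|\cD A|\lesssim A,\qquad|\cD\partial_yA|\lesssim r,\qquad|\cD B|\lesssim B .
\]
The quotient $Q=\zeta\zeta'/A$ satisfies $|\cD Q|\lesssim Q$. So every admissible derivative of $\log(1+Q)$ of positive order is $\lesssim Q/(1+Q)\le\log(1+Q)$. This proves the first claim, and the second follows from the product rule.

For the third, let $Z=\partial_y+\partial_{y'}$. Then $|Z(z-z')|\lesssim r$, so $|ZA|\lesssim r^2$ and $|Z\partial_yA|\lesssim r$. Moreover $|Z(\zeta\zeta')|+|ZB|\lesssim r_+$. The product rule again gives the claim.
\end{proof}

\begin{lemma}\label{tangential}
The estimates \eqref{low}, \eqref{skew} and \eqref{expand} hold.
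\end{lemma}

\begin{proof}
Let $\Gamma(X;x',y')=\int_0^{y'}G(X;x',\bar y)\dd\bar y$, which is smooth for $x\ne x'$. For fixed $\xi\ne0$ and labels $\lambda,\lambda'$, consider the curve
\[
P(x)=\big(x,\,h(x,\lambda);\ x-\xi,\,h(x-\xi,\lambda')\big).
\]
By \eqref{split}, the contributions of $\psi_{\sf s}$ to $\Psi$ and $V$ are
\[
\Psi_{\sf s}=\iint\Gamma(P)\dd\xi\dd\mu(\lambda'),\qquad V_{\sf s}=\iint(\partial_y\Gamma)(P)\dd\xi\dd\mu(\lambda').
\]
We differentiate in $x$ at fixed $\xi$. The $k$-th derivative of $f(P)$ is a sum of terms
\begin{equation}\label{faa}
D^jf(P)\big[P^{(k_1)},\dots,P^{(k_j)}\big],\qquad k_1+\dots+k_j=k .
\end{equation}
Call such a term \emph{low} if all $k_i\le m$, and denote any low term by $Lf$. We also count $f(P)$ itself as low.

By \eqref{boot}, $h\approx\lambda$ and the map $(x,\lambda)\mapsto(x,h)$ is bi-Lipschitz. At $P$ we thus have $r\approx|\xi|+|\lambda-\lambda'|$ and $r_+\approx|\xi|+\lambda+\lambda'$. The bound on $F$ and the Sobolev embedding bound $h(\cdot,\lambda)$ in $C^{s-2}$, and $s-2\ge m+2$. For $k\le m$, the function $\partial_x^kh$ is therefore Lipschitz in $x$. It is also Lipschitz in $\lambda$, by the bound on $N$, and it vanishes at $\lambda=0$. Hence $P^{(k)}$ is admissible for $1\le k\le m$.

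\emph{Low terms.} By Lemma \ref{green},
\begin{equation}\label{LG}
|LG|\lesssim G(P)\lesssim\log\Big(1+\frac{\lambda\lambda'}{\xi^2}\Big),\qquad\int\log\Big(1+\frac{\lambda\lambda'}{\xi^2}\Big)\dd\xi\lesssim\sqrt{\lambda\lambda'} .
\end{equation}
To treat $\Gamma$, let $P_\ell$ denote $P$ with $\lambda'$ replaced by $\ell$. For $k_i\le m$ and small parameters $\tau_i$, the substitution $\bar y=(h+\sum\tau_i\partial_x^{k_i}h)(x-\xi,\ell)$ gives
\[
\Gamma\Big(P+\sum\tau_iP^{(k_i)}\Big)=\int_0^{\lambda'}G\Big(P_\ell+\sum\tau_iP_\ell^{(k_i)}\Big)\Big(\rho+\sum\tau_i\partial_x^{k_i}\rho\Big)(x-\xi,\ell)\dd\ell .
\]
The same formula holds with $\partial_y\Gamma$ and $\partial_yG$ in place of $\Gamma$ and $G$. We differentiate once in each $\tau_i$ at $\tau=0$ and apply Lemma \ref{green}. The integrals that arise are controlled by
\[
J(\lambda,\ell):=\int\frac{{\rm d}\xi}{(|\xi|+|\lambda-\ell|)(|\xi|+\lambda+\ell)}\lesssim\frac1{\lambda+\ell}\Big(1+\log\frac{\lambda+\ell}{|\lambda-\ell|}\Big).
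\]
Rescaling $\ell$ by $\lambda$ shows that
\begin{equation}\label{J}
\int_0^{\lambda'}\ell J(\lambda,\ell)\dd\ell\lesssim\lambda',\qquad\int_0^{\lambda'}J(\lambda,\ell)\dd\ell\lesssim\log\Big(1+\frac{\lambda'}\lambda\Big).
\end{equation}
From \eqref{LG} and \eqref{J} we obtain
\begin{equation}\label{LGamma}
\int\sup_x|L\Gamma|\dd\xi\lesssim\lambda'\sqrt\lambda,\qquad\int\sup_x|L\partial_y\Gamma|\dd\xi\lesssim\lambda' .
\end{equation}
Both bounds are integrable against $\mu$, by \eqref{moment}. With constants depending on $\varepsilon$, every $P^{(k)}$ is admissible, so the same bounds justify differentiation under the integral sign to all orders.

\emph{Proof of \eqref{low}.} The contributions of $\psi_b$ are bounded by Lemma \ref{interior}. By \eqref{LGamma}, so are all terms coming from $\psi_{\sf s}$, except for the term of $\partial_x^{m+1}V_{\sf s}$ with $j=1$. Let $f=\partial_x^{m+1}h(x,\lambda)$ and $f'=\partial_x^{m+1}h(x-\xi,\lambda')$. The integrand of the remaining term is
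\begin{equation}\label{top}
f\,\partial_y^2\Gamma+f'\,\partial_{y'}\partial_y\Gamma=f\,(\partial_y+\partial_{y'})\partial_y\Gamma+(f'-f)\,\partial_yG .
\end{equation}
The difference $h(\cdot,\lambda)-h(\cdot,\lambda')$ is $O(|\lambda-\lambda'|)$ in $C^m$ and $O(1)$ in $C^{2m-2}$. By interpolation, it is $O(|\lambda-\lambda'|^\beta)$ in $C^{m+1}$. Consequently,
\[
|f|\lesssim\lambda^\beta,\qquad|f'-f|\lesssim r^\beta .
\]
Since $\partial_yG$ vanishes when the second point lies on the wall,
\[
(\partial_y+\partial_{y'})\partial_y\Gamma=\int_0^{y'}(\partial_y+\partial_{\bar y})\partial_yG(X;x',\bar y)\dd\bar y .
\]
By Lemma \ref{green} and \eqref{J}, the integral in $\xi$ of the absolute value of \eqref{top} is at most a constant times
\[
\lambda^\beta\log\Big(1+\frac{\lambda'}\lambda\Big)+\int\frac{\lambda'\,|\xi|^{\beta-1}}{|\xi|+\lambda'}\dd\xi\lesssim(\lambda')^\beta .
\]
This is integrable against $\mu$ by \eqref{moment}, and \eqref{low} follows.

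\emph{Proof of \eqref{skew}.} By \eqref{LG}, Young's inequality and \eqref{moment},
\[
\|\cG f(\cdot,\lambda)\|_{L^2}\lesssim\sqrt\lambda\int\sqrt{\lambda'}\,\|f(\cdot,\lambda')\|_{L^2}\dd\mu(\lambda')\lesssim\sqrt\lambda\,\|f\|_\mu .
\]
In particular, $\cG$ is bounded on $L^2({\rm d}x\dd\mu)$. Since $G$ is symmetric, for smooth $f$ we have
\[
2\langle f,\cG\partial_xf\rangle_\mu=\iiiint G(P)\,\partial_x\big[f(x,\lambda)f(x-\xi,\lambda')\big]\dd x\dd\xi\dd\mu(\lambda)\dd\mu(\lambda').
\]
We integrate by parts in $x$. The derivative $\partial_x[G(P)]$ is a low term, so it is $O(G(P))$ by \eqref{LG}. The result is $\lesssim\langle|f|,\cG|f|\rangle_\mu\lesssim\|f\|_\mu^2$.

\emph{Proof of \eqref{expand}.} For $k\ge2$ the vector $P^{(k)}$ has only vertical components, and $\partial_{y'}\Gamma=G$. So the term with $j=1$ in $\partial_x^k\Psi_{\sf s}$ is $V_{\sf s}\partial_x^kh+\cG\partial_x^kh$. In every other term \eqref{faa}, all $k_i$ are at most $k-1$. At most one of them exceeds $m$, because $k\le2m+1$.

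Low terms contribute $O(\sqrt\lambda)$ by \eqref{LGamma}. A term with $k_1>m$ has the form
\[
\partial_x^{k_1}h(x,\lambda)\,L\partial_y\Gamma+\partial_x^{k_1}h(x-\xi,\lambda')\,LG .
\]
By \eqref{LGamma}, \eqref{LG} and \eqref{skew}, its contribution has $L^2(\T)$ norm
\[
\lesssim\|h(\cdot,\lambda)\|_{H^{k-1}}+\sqrt\lambda\,\|\partial_x^{k_1}h\|_\mu\lesssim\|h(\cdot,\lambda)\|_{H^{k-1}}+\sqrt\lambda,
\]
where we used $k_1\le s$ and the bound on $E$.

It remains to expand $\partial_x^k[\psi_b(x,h)]$. One term is $(\partial_y\psi_b)\partial_x^kh$, which completes $V\partial_x^kh$. Another is $(\partial_x^k\psi_b)(x,h)$, which is $O(\lambda)$ because $\psi_b$ vanishes on the wall. The others are products of derivatives of $h$ of order at most $k-1$, with coefficients that are bounded by Lemma \ref{interior}. At most one factor has order above $m$, so each product is $O(\|h(\cdot,\lambda)\|_{H^{k-1}})$ in $L^2(\T)$.
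\end{proof}

\section{Uniqueness among weak solutions}\label{secunique}

We next compare the solution just constructed with an arbitrary competitor. The competitor is not assumed to have a layer, or even to keep its large vorticity near the wall.

\begin{theorem}[uniqueness]\label{unique}
Let $\omega_0$ have a monotone layer of order $\alpha$, and let $u$ be the solution on $[-T,T]$ constructed in Theorem \ref{exist}.
\begin{enumerate}
\item Every Lagrangian solution on $[-T,T]$ with bounded velocity and initial vorticity $\omega_0$ coincides with $u$.
\item If $\alpha<1/2$, every weak solution on $[-T,T]$ with vorticity in $L^\infty_tL^2_x$ and initial vorticity $\omega_0$ coincides with $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
The second statement follows from the first. Indeed, such a solution is Lagrangian, and $\omega_0\in L^p$ for some $p>2$. Its vorticity is thus bounded in $L^p$, and its velocity is bounded.

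Let $\tilde u$ be a Lagrangian solution with bounded velocity. From now on, $\mu$ and $b_0$ are the objects of Step 1 before approximation. For a function $f_0$, we write $f$ and $\tilde f$ for its transports by the flows of $u$ and $\tilde u$, and we set $\delta f=\tilde f-f$. Both vorticities then split as in \eqref{split}. Let $w=\tilde u-u$, and write $w=w_{\sf s}+w_b$ for the velocities generated by $\delta\omega_{\sf s}$ and $\delta b$.

The bounds on $\nabla u$, $d$ and $(5-d)b$ in Lemma \ref{interior} pass to the limit, as does the Lipschitz continuity of $\partial_xh$ in $(x,\lambda)$. Constants may now depend on $\|\tilde u\|_{L^\infty}$. We consider $t\ge0$; negative times are treated in the same way.

\emph{Step 1: a distance between the layers.} Choose $\sigma_0>0$ with $h(x,3,t)+\sigma_0\le h(x,7/2,t)$ for all $x$ and $t$. For $0<\lambda\le3$, let
\[
k_\lambda=\min\{y-h(x,\lambda,t),\,\sigma_0\},
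\]
extended by $\sigma_0$ to the rest of $\Omega$. This function is Lipschitz in space and time, and it is negative exactly on $\{d<\lambda\}$. Put
\[
I_\lambda=\one_{\{\tilde d<\lambda\}}-\one_{\{d<\lambda\}},\qquad\cH_\lambda=\int_\Omega I_\lambda k_\lambda=\int_\Omega|I_\lambda||k_\lambda|,\qquad\cH=\int\cH_\lambda\dd\mu(\lambda).
\]
Both flows preserve area, so $\|I_\lambda\|_{L^1}\lesssim\lambda$. By \eqref{moment}, $\cH$ is finite, and the integrations in $\lambda$ below are legitimate. Note that $\delta\omega_{\sf s}=\int I_\lambda\dd\mu$.

Let $\theta$ be a smooth function of $d$ that equals $1$ for $d\le7/2$ and vanishes for $d\ge4$. Define
\[
n=\theta\,\big(\nabla y-(\partial_xh)(x,d,t)\nabla x\big).
\]
This field is Lipschitz on $\overline\Omega$. It is normal to $\partial\Omega$, because $\partial_xh(x,0,t)=0$. We claim that, almost everywhere,
\begin{equation}\label{calib}
|\nabla k_\lambda-n|\lesssim|k_\lambda|,\qquad|(\partial_t+u\cdot\nabla)k_\lambda|\lesssim|k_\lambda| .
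\end{equation}
It suffices to check this for the approximate solutions, since $k_\lambda$ and $n$ converge uniformly with bounded Lipschitz norms, and the velocities converge strongly.

Where $k_\lambda=\sigma_0$ there is nothing to prove. Elsewhere $\theta=1$ and
\[
k_\lambda=\int_\lambda^d\rho(x,\ell,t)\dd\ell,\qquad|k_\lambda|\approx|d-\lambda| .
\]
The first inequality holds because $\partial_xh$ is Lipschitz in $\lambda$. The second holds because $d$ is constant along trajectories, while $\partial_t\rho$, $\partial_x\rho$ and $V$ are bounded.

We now test the transport equations for the two indicator functions against $k_\lambda$. Since $w$ is divergence free and tangent to $\partial\Omega$,
\[
\int_{\{d<\lambda\}}w\cdot\nabla k_\lambda=\int_\Omega w\cdot\nabla\min\{k_\lambda,0\}=0 .
\]
It follows that
\[
\frac{{\rm d}\cH_\lambda}{{\rm d}t}=\int_\Omega I_\lambda\,(\partial_t+u\cdot\nabla)k_\lambda+\int_\Omega I_\lambda\,w\cdot\nabla k_\lambda .
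\]
We use \eqref{calib} and the boundedness of $w$, and integrate against $\mu$. This gives
\[
\frac{{\rm d}\cH}{{\rm d}t}\le C\cH+\int_\Omega\delta\omega_{\sf s}\,w\cdot n=C\cH+\int_\Omega\delta\omega\,w\cdot n-\int_\Omega\delta b\,w\cdot n .
\]
Write $v^\perp=(-v_2,v_1)$. The field $\tau=n^\perp$ is tangent to $\partial\Omega$, and $\delta\omega\,w^\perp=w\cdot\nabla w-\frac12\nabla|w|^2$. As $w\in W^{1,p}\cap L^\infty$, we may integrate by parts, with no boundary terms:
\begin{equation}\label{rellich}
\int_\Omega\delta\omega\,w^\perp\cdot\tau=\int_\Omega\Big(\frac12|w|^2\operatorname{div}\tau-w\cdot(w\cdot\nabla)\tau\Big).
\end{equation}
Since $w^\perp\cdot\tau=w\cdot n$, we conclude that
\begin{equation}\label{Hest}
\frac{{\rm d}\cH}{{\rm d}t}\lesssim\cH+\|w\|_{L^2}^2+\|\delta b\|_{L^2(\{d<4\})}^2 .
\end{equation}

\emph{Step 2: the remainder near the wall.} Let $\vartheta=(5-d)b$ and
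\[
M=\|\delta d\|_{L^2}^2+\|\delta\vartheta\|_{L^2}^2 .
\]
Let $f$ be $d$ or $\vartheta$. The norms $\|f\|_{L^2}$ and $\|\tilde f\|_{L^2}$ are constant. Since $f$ is Lipschitz, we can test the equation for $\tilde f$ against it, and we get
\[
\frac{{\rm d}}{{\rm d}t}\|\delta f\|_{L^2}^2=-2\int_\Omega\tilde f\,w\cdot\nabla f=-2\int_\Omega\delta f\,w\cdot\nabla f .
\]
We also have the identity $(5-d)\,\delta b=\delta\vartheta+\tilde b\,\delta d$. Therefore
\begin{equation}\label{Mest}
\frac{{\rm d}M}{{\rm d}t}\lesssim M+\|w\|_{L^2}^2,\qquad\|\delta b\|_{L^2(\{d<4\})}^2\lesssim M .
\end{equation}

\emph{Step 3: the remainder in the interior.} Here we use Yudovich's argument \cite{Y63}. Let $\varphi$ be the stream function of $w_b$, so that $\nabla\varphi=w_b^\perp$. The equation
\[
\partial_t\delta b+\operatorname{div}(\delta b\,u+\tilde b\,w)=0
\]
has a bounded flux. Thus $w_b$ is Lipschitz in time with values in $L^2$, and
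\[
\frac12\frac{{\rm d}}{{\rm d}t}\|w_b\|_{L^2}^2=\int_\Omega\tilde b\,w\cdot\nabla\varphi+\int_\Omega\delta b\,\theta u\cdot\nabla\varphi+\int_\Omega\delta b\,w_b^\perp\cdot(1-\theta)u .
\]
The first two terms are $\lesssim\|w\|_{L^2}^2+\|w_b\|_{L^2}^2+M$, by \eqref{Mest}.

To the third we apply \eqref{rellich}, with $\delta b$ and $w_b$ in place of $\delta\omega$ and $w$, and with $\tau=(1-\theta)u$. This field has compact support in $\Omega$, and $\|\nabla\tau\|_{L^q}\lesssim q$ by Lemma \ref{interior}. Since $\delta b$ is bounded, so is $w_b$. H\"older's inequality now gives, for every $2\le q<\infty$,
\begin{equation}\label{best}
\frac{{\rm d}}{{\rm d}t}\|w_b\|_{L^2}^2\lesssim\|w\|_{L^2}^2+\|w_b\|_{L^2}^2+M+q\,\|w_b\|_{L^2}^{2-2/q}.
\end{equation}

\emph{Step 4: conclusion.} Let $Y=\cH+M+\|w_b\|_{L^2}^2$. This is a Lipschitz function of time with $Y(0)=0$. Lemma \ref{coercive} below shows that $\|w_{\sf s}\|_{L^2}^2\lesssim\cH$, so $\|w\|_{L^2}^2\lesssim Y$. Add \eqref{Hest}, \eqref{Mest} and \eqref{best}, and choose $q=\log(e^2+1/Y)$ where $Y>0$. We find
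\[
\frac{{\rm d}Y}{{\rm d}t}\lesssim Y\log\Big(e^2+\frac1Y\Big).
\]
By Osgood's lemma, $Y$ vanishes identically. Hence $\tilde u=u$.
\end{proof}

It remains to show that $\cH$ controls the velocity generated by the difference of the layers.

\begin{lemma}\label{coercive}
With the notation of the preceding proof, $\|w_{\sf s}\|_{L^2}^2\lesssim\cH$.
\end{lemma}

\begin{proof}
By duality, it suffices to prove that, for $\phi\in C_c^\infty(\Omega)$,
\[
\iint_\Omega|I_\lambda||\phi|\dd\mu(\lambda)\lesssim\cH^{1/2}\|\nabla\phi\|_{L^2}.
\]
For each $\lambda\le3$, we divide $\Omega$ into $S_\lambda=\{d<7\lambda/6\}$ and its complement.

On $S_\lambda$ we have $y\lesssim\lambda$ and $|k_\lambda|\gtrsim|y-h(x,\lambda)|$. Let $e(x)$ be the length of the vertical section of $S_\lambda\cap\{I_\lambda\ne0\}$ above $x$. The integral of $|y-h|$ over any set of length $e$ is at least $e^2/4$. Hence $\|e\|_{L^2(\T)}^2\lesssim\cH_\lambda$. Moreover $|\phi(x,y)|\le\sqrt y\,\|\partial_y\phi(x,\cdot)\|_{L^2(0,y_0)}$, and so
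\[
\int_{S_\lambda}|I_\lambda||\phi|\lesssim\sqrt\lambda\,\cH_\lambda^{1/2}\|\nabla\phi\|_{L^2}.
\]
The Cauchy--Schwarz inequality and \eqref{moment} give the required bound for this part.

Outside $S_\lambda$ we have $I_\lambda=\one_{\{\tilde d<\lambda\}}$ and $k_\lambda\gtrsim\sigma$, where $\sigma=\dist(\cdot,\partial\Omega)$. By the Cauchy--Schwarz inequality, this part is at most a constant times
\[
\cH^{1/2}\Big(\int_\Omega\tilde\omega_{\sf s}\,\frac{\phi^2}\sigma\Big)^{1/2}.
\]
Now $\tilde\omega_{\sf s}=\operatorname{curl}\tilde u-\tilde b$, and both $\tilde u$ and $\tilde b$ are bounded. An integration by parts and Hardy's inequality give
\[
\int_\Omega\tilde\omega_{\sf s}\,\frac{\phi^2}\sigma\lesssim\int_\Omega\Big(\frac{|\phi||\nabla\phi|}\sigma+\frac{\phi^2}{\sigma^2}\Big)\lesssim\|\nabla\phi\|_{L^2}^2 .\qedhere
\]
\end{proof}

\begin{remark}[Continuous dependence]
Let $\alpha<1/2$. Suppose that $\omega_0^j\to\omega_0$ in $L^2$, and let $u^j$ be any weak solutions with these data and with vorticity in $L^\infty_tL^2_x$. Then $u^j\to u$ in $C([-T,T];L^2)$. Indeed, the $u^j$ are Lagrangian, so their vorticities are uniformly bounded in $L^2$. They are thus bounded in $H^1$, with time derivatives bounded in $L^{3/2}$, and form a precompact sequence. Every limit point is a weak solution with vorticity in $L^\infty_tL^2_x$, and equals $u$ by Theorem \ref{unique}.
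\end{remark}

\begin{remark}[The role of monotonicity and of the wall]
Monotonicity of $W$ makes $\mu$ nonnegative, so that $E$ and $\cH$ are coercive. The wall makes the Green function vanish, which supplies the powers of $\lambda$ in \eqref{LG} and \eqref{LGamma} that compensate for the infinite mass of $\mu$. If the vorticity tends to $+\infty$ along an interior curve, both properties are lost, and our argument does not apply.
\end{remark}

\begin{remark}[Can the layer break down?]\label{global}
Our results are local in time. By \eqref{contour}, the spacing $\rho$ of the level curves obeys a continuity equation. For a power law, it also determines the coefficient of the singularity, and hence feeds back into the slip velocity that compresses it. We do not know whether $\rho$ can reach $0$ or $\infty$ at the wall in finite time, or whether uniqueness would be lost afterwards. The endpoint $\alpha=1$, which corresponds to the logarithmic law of the wall, is also left open.
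\end{remark}

\end{document}
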